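\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\AC}{AC}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Integral points on adjoint orbits and Lusztig--Spaltenstein induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

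\begin{abstract}
We determine the order of growth of the number of integral points on every adjoint orbit of a simple Lie algebra over $\Q$. We get an asymptotic formula whenever the orbit and its asymptotic cone have the same dimension. This extends the Eskin--Mozes--Shah count of integer matrices with a given irreducible characteristic polynomial to all Lie types and to polynomials with repeated roots.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbf{G}$ be a simply-connected, almost $\Q$-simple algebraic group over $\Q$. Let $\g$ be the Lie algebra of $G=\mathbf{G}(\R)$. Fix a norm on $\g$ and a lattice $\Lambda\subset\g_\Q$. For an adjoint $G$-orbit $\cO\subset\g$, set
\[ N_\cO(T)=\#\{X\in\cO\cap\Lambda \mid |X|\leq T\}. \]
The problem of counting integral points on a homogeneous variety was taken up by Duke--Rudnick--Sarnak \cite{DRS} and Eskin--McMullen \cite{EM}, who treated symmetric varieties. In \cite{EMS1}, Eskin--Mozes--Shah brought unipotent flows into the subject. They proved that the number of integer $k\times k$ matrices of norm at most $T$ with a given irreducible characteristic polynomial is asymptotic to $cT^{k(k-1)/2}$.

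Shapira--Zheng \cite{SZ} and Zhang \cite{Z1} allowed reducible polynomials with distinct roots, where a power of $\log T$ appears. Zhang \cite{Z2,Z3} also studied translates of a closed orbit of a more general subgroup. Matrices with repeated eigenvalues are considered in the recent papers \cite{BGS,Hab,LSZ}, and we claim no novelty for $\mathfrak{sl}_k$. To our knowledge, the growth of $N_\cO(T)$ for a general pair $(\g,\cO)$ has remained open. If $\cO$ is not closed, then its stabilizer is not reductive, and $\cO\cap\Lambda$ consists of infinitely many orbits of an arithmetic group. The sum of their separate main terms may diverge.

In this paper, we show that the growth is governed by two invariants of $\cO$. The first one is real. The asymptotic cone $\AC(\cO)$ is the set of all limits of $\epsilon_iX_i$ with $X_i\in\cO$ and $\epsilon_i\to0^+$. It is a union of nilpotent orbits. Write
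\[ \dim\cO=2n,\qquad \dim\AC(\cO)=2d. \]
The second one is rational. A parabolic subalgebra $\p\ni X$ with nilradical $\n$ is said to {\it induce} $X$, if the complex orbit of $X$ meets $X+\n_\C$ in a dense subset. The {\it corank} of a rational parabolic subalgebra is the $\Q$-rank of the center of its Levi factor. Let $b$ be the largest corank of a rational parabolic subalgebra which induces some element of $\cO\cap\Lambda$. Our main result is deduced from Proposition \ref{prop:upper} in Section \ref{sect:cusp} and Theorem \ref{thm:slice} in Section \ref{sect:connection}.

\begin{theorem}\label{mainthm}
Let $\cO$ be an unbounded adjoint orbit which meets $\Lambda$.
\begin{enumerate}
\item We have $N_\cO(T)\asymp T^d(\log T)^b$ as $T\to\infty$.
\item Assume that $d=n$ or $b=0$. Then $N_\cO(T)\sim c\,T^d(\log T)^b$ with $c>0$. More precisely, for any $f\in C_c(\g)$,
\[ \lim_{T\to\infty}\frac{1}{T^d(\log T)^b}\sum_{X\in\cO\cap\Lambda}f(X/T)=\int f\,d\mu, \]
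where $\mu$ is a sum of nonzero invariant measures on the $2d$-dimensional orbits in $\AC(\cO)$.
\end{enumerate}
\end{theorem}

When $d<n$ and $b>0$, we obtain the exact order of growth but not an asymptotic formula. Our constants depend on $\cO$, and we give no error term.

As in \cite{DRS,EM}, we let the lattice vary. The asymptotic behavior of orbital measures is due to Barbasch--Vogan \cite{BV}, and Harris \cite{Har} described it by Slodowy slices. We use these slices to turn the dilation of $\g$ into a diagonal flow on the space of lattices. The mass which stays in a compact set is equidistributed by the method of Shah--Weiss \cite{SW} for epimorphic subgroups. The main task is to find how much mass has arrived from the cusps at a given time. We show that, when $d=n$, only the inducing parabolic subalgebras can delay it. Their role is similar to the one they play in the trace formula, cf.\,\cite{FL}, and they give rise to polytopes like those of \cite{SZ,Z1}.

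In Section \ref{sect:applications}, we derive the following consequences of Theorem \ref{mainthm}.

\begin{theorem}\label{thm:application}
\begin{enumerate}
\item The asymptotic formula holds for every unbounded orbit meeting $\Lambda$ if $G$ is a complex group. For any $G$, it holds for those orbits on which $\ad X$ has only real eigenvalues.
\item Suppose that $X_0\in\Lambda$ is $G$-conjugate to a point of a Kostant slice in $\g$. The number of $X\in\Lambda$ with $|X|\le T$ at which all invariant polynomials take the same values as at $X_0$ is asymptotic to $c\,T^{(\dim\g-\rk\g_\C)/2}(\log T)^b$ with $c>0$. Here $b$ is the $\Q$-rank of the centralizer of the semisimple part of $X_0$.
\item Let $p\in\Z[z]$ be any even monic polynomial of degree $2k\geq 2$. The number of $X\in\mathfrak{sp}_{2k}(\Z)$ with $|X|\leq T$ and characteristic polynomial $p$ is asymptotic to $c\,T^{k^2}(\log T)^b$ with $c>0$. Here $b$ is the largest number of irreducible factors, counted with multiplicity, of a polynomial $q\in\Q[z]$ such that $q(z)q(-z)$ divides $p(z)$.
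\end{enumerate}
\end{theorem}

\section{Notation and Preliminaries}

In Sections \ref{subsect:lattices}--\ref{subsect:slices} and in Section \ref{sect:cusp}, $\mathbf{G}$ may be any simply-connected semisimple group over $\Q$, and $\cO$ any orbit meeting $\Lambda$. We write $gX$ for the adjoint action, and set $\ell=\dim\g$. In the proofs we use a Euclidean norm. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{The space of lattices}\label{subsect:lattices}
Let $\Gamma$ be the stabilizer of $\Lambda$ in $\mathbf{G}(\Q)$. Set $\cX=G/\Gamma$, with its invariant probability measure $dx$. For $x=g\Gamma$, set $\Lambda_x=g\Lambda$. A subspace of $\g$ is {\it $x$-rational} if it is spanned by vectors of $\Lambda_x$.

A {\it sublattice} will always mean a nonzero primitive subgroup $W$ of a Euclidean lattice. We denote its covolume in its span by $\cov W$, and its first and last successive minima by $\lambda_{\min}(W)$ and $\lambda_{\max}(W)$. Set
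\[ \hgt x=\max(0,-\log\lambda_{\min}(\Lambda_x)),\qquad \cX_R=\{x\mid\hgt x\le R\}. \]
Each $\cX_R$ is compact. By Minkowski's theorem, $\cov W\gg e^{-\ell R}$ for all $W\subset\Lambda_x$ with $x\in\cX_R$.

Let $\fa$ be the Lie algebra of a maximal $\Q$-split torus, with root spaces $\g_\beta$, simple roots $\Pi$ and closed chamber $\fa^+$. For $I\subset\Pi$, let $\p_I=\fm_I\oplus\n_I$ be the standard parabolic subalgebra such that the simple roots occurring in $\n_I$ are those of $I$. It has corank $|I|$. Let $2\rho_I(H)$ be the trace of $H\in\fa$ on $\n_I$, and set $\rho=\rho_\Pi$.

By reduction theory \cite{Bo}, there is a compact neighborhood $\mathcal{C}$ of $1$ in $G$ such that $\cX$ is covered by the {\it cells}
\[ \mathcal{C}e^{-H}\gamma\Gamma, \]
where $H$ runs over the points of a lattice in $\fa^+$ and $\gamma$ over a finite subset of $\mathbf{G}(\Q)$ containing $1$. For any $H\in\fa^+$, this set has volume $\asymp e^{-2\rho(H)}$, and $1+\hgt x\asymp1+|H|$ on it.

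Our basic object is the $G$-invariant Radon measure $m$ on $\g\times\cX$ given by
\[ m(F)=\int_\cX\sum_{X\in\cO\cap\Lambda_x}F(X,x)\,dx. \]
Let $m_t$ be its image under $(X,x)\mapsto(e^{-t}X,x)$.

\subsection{Induction}
Let $\p=\fm\oplus\n$ be a parabolic subalgebra of $\g_\C$. For $X\in\p$, let $\bar X$ be its image in $\fm$. Let $\cO_X$ be the $\mathbf{G}(\C)$-orbit of $X$, and let $\cO_{\bar X}$ be the orbit of $\bar X$ under the Levi subgroup.

\begin{lemma}\label{lemma:induction}
\begin{enumerate}
\item We have $\dim\g_\C^X\ge\dim\fm^{\bar X}$, with equality if and only if $\p$ induces $X$. In that case $\g_\C^X\subset\p$, and $\cO_X\cap(\cO_{\bar X}+\n)$ is a single orbit of the parabolic subgroup.
\item We have $\dim(\cO_X\cap(X+\n))\le\frac12(\dim\cO_X-\dim\cO_{\bar X})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For nilpotent $X$, see \cite[Theorem 1.3]{LS} and \cite[Proposition 1.2]{Lu}. In general, after conjugating by $N=\exp\n$, the Jordan decomposition $X=s+u$ has $s\in\fm$. Then $X+\n\cong N\times^{N^s}(s+\bar u+\n^s)$, which reduces both parts to the nilpotent element $u\in\p^s\subset\g_\C^s$.
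\end{proof}

Only finitely many orbits $\cO_{\bar X}$ arise from a given $\cO_X$. Hence the pairs $(X',\p')$, with $X'\in\cO_X$ and $\p'$ inducing $X'$, form a finite \'etale cover of $\cO_X$.

\subsection{Slodowy slices}\label{subsect:slices}
Let $\{\se,\sh,\mathsf{f}\}$ be an $\mathfrak{sl}_2$-triple in $\g$, possibly zero. Set
\[ S=\se+\g^{\mathsf f},\qquad a_t=\exp(t\sh/2),\qquad \theta_t(Z)=e^{-t}a_tZ,\qquad 2n_\se=\dim G\se. \]
The flow $\theta_t$ contracts $S$ to $\se$ at rate at least $e^{-t}$, with Jacobian $e^{-t(\dim S+n_\se)}$. The action map $\pi:G\times S\to\g$ is a submersion, and $G\se\cap S=\{\se\}$. It follows that:
\begin{itemize}
\item $\se\in\AC(\cO)$ if and only if $\cO\cap S\ne\emptyset$, and then $\dim(\cO\cap S)=2n-2n_\se$;
\item the orbit of any nilpotent element of $S\setminus\{\se\}$ has dimension greater than $2n_\se$.
\end{itemize}
In particular $d\le n$. If $n_\se=d$, then $\cO\cap S$ is bounded, since otherwise $\theta_t$ would produce a point of $\AC(\cO)$ in $S\setminus\{\se\}$.

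We restrict invariant measures to $S$ by Harish-Chandra's method. Let $\nu_X$ be the smooth measures on the fibers of $\pi$ such that $dg\,dZ=\int\nu_X\,dX$. For a $G$-invariant Radon measure $m'$ on $\g\times\cX$, the measure
\[ F\mapsto\iint F(g,Z,g^{-1}x)\,d\nu_X(g,Z)\,dm'(X,x) \]
on $G\times S\times\cX$ is left invariant in $g$. We write it as $dg\otimes m'|_S$. The map $m'\mapsto m'|_S$ is continuous for vague convergence.

\begin{lemma}\label{lemma:holonomy}
Let $c>0$, and let $h$ be a smooth map from an open subset $S'\subset S$ to $G$. Suppose that $\vartheta(Z)=c\,h(Z)Z$ is a diffeomorphism of $S'$ onto an open subset of $S$, with Jacobian $J>0$. Let $m''$ be the image of $m'$ under $X\mapsto cX$. Then, over $\vartheta(S')$, the measure $m''|_S$ is the image of $c^{-\ell}J\,m'|_S$ under $(Z,x)\mapsto(\vartheta(Z),h(Z)x)$.
\end{lemma}
\begin{proof}
The map $\Theta(g,Z)=(gh(Z)^{-1},\vartheta(Z))$ has Jacobian $J$, and $\pi\circ\Theta=c\pi$. Hence $\nu_{cX}=c^{-\ell}\Theta_*(J\nu_X)$ over $\vartheta(S')$. Substitute this in the definition.
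\end{proof}

Set $\sigma=m|_S$, and let $\sigma_t$ be its image under $(Z,x)\mapsto(\theta_tZ,a_tx)$. By Lemma \ref{lemma:holonomy}, $m_t|_S=e^{n_\se t}\sigma_t$. For $0\le k\in C_c(G\times S)$, the function $\bar k(X)=\int k\,d\nu_X$ belongs to $C_c(\g)$ and is positive on $\pi(\{k>0\})$. For any Borel function $\Phi\ge0$, we get
\begin{equation}\label{eq:slice}
\int\bar k(X)\Phi(X,x)\,dm_t=e^{n_\se t}\iint k(g,Z)\Phi(gZ,gx)\,d\sigma_t\,dg.
\end{equation}
Thus bounds pass in both directions between $m_t$ and $e^{n_\se t}\sigma_t$, at the cost of moving the sets by a compact subset of $G$.

\subsection{Unipotent flows}\label{subsect:flows}
A function $F$ is {\it $(C,\alpha)$-good} on a ball, if $|F|<\epsilon\sup_B|F|$ holds on a proportion at most $C\epsilon^\alpha$ of each subball $B$, for all $\epsilon>0$. Polynomials of bounded degree are uniformly good on $\R^k$, see \cite[Lemma 3.2]{BKM}. The elements of a finite-dimensional space of analytic functions are uniformly good on some neighborhood of any given point, see \cite[Proposition 3.4]{KM}.

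\begin{theorem}[{\cite[Theorem 2.2]{Kl}}]\label{thm:KM}
Let $\Delta\subset\R^j$ be a lattice, $B\subset\R^k$ a ball, $L>0$, and $h:3^jB\to\mathrm{GL}_j(\R)$ a continuous map. Suppose that for each sublattice $W\subset\Delta$, the function $\cov(h(y)W)$ is $(C,\alpha)$-good on $3^jB$, and its supremum on $B$ is at least $L^{\rk W}$. Then $\lambda_{\min}(h(y)\Delta)<\epsilon L$ on a proportion $O(\epsilon^\alpha)$ of $B$. The constant depends only on $C,\alpha,j,k$.
\end{theorem}

The next statement combines \cite{Ra}, \cite[Theorem 1.1]{MS} and \cite[Proposition 3.2]{Sh}.

\begin{theorem}\label{thm:MS}
Let $U\subset G$ be a connected unipotent subgroup. Suppose that a sequence of ergodic $U$-invariant probability measures $\eta_i$ on $\cX$ converges to a probability measure $\eta$. Then $\eta$ is the homogeneous measure on a closed orbit $gF\Gamma/\Gamma$, where $F=\mathbf{F}(\R)^\circ$ for a $\Q$-subgroup $\mathbf F$. Moreover, there are $g_i\to g$ such that $\eta_i$ is supported on $g_iF\Gamma/\Gamma$ for large $i$.
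\end{theorem}

Assume now that $\mathbf G$ and $\cO$ are as in Theorem \ref{mainthm}. Let $\se\in\AC(\cO)$ have $n_\se=d$. Let $\mathfrak u$ be the sum of the positive weight spaces of $\sh$ in $\g^\se$, and set $U=\exp\mathfrak u$. Fix a closed ball $B\subset U$ centered at $1$, in exponential coordinates.

Let $G^{\rm nc}$ be the product of the noncompact simple factors of $G$. If $\cX$ is not compact, then $G^{\rm nc}=G$. A nonzero rational point has a nonzero component in every simple ideal of $\g$. The criterion in Section \ref{subsect:slices} shows that $\AC(\cO)$ is the product of the asymptotic cones of the factors of $\cO$. Hence $\se$ has a nonzero component in every noncompact simple ideal.

For a finite-dimensional $G$-module $V$, write $V=V^0\oplus V'$, where $V^0$ is the space of $G^{\rm nc}$-invariants and $V'$ is its invariant complement.

\begin{lemma}\label{lemma:expand}
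\begin{enumerate}
\item The weights of $\sh$ on $(V')^U$ are positive.
\item There is $c>0$ with the following property. If $s\ge 1/c$ and $\hgt x\le cs$, then $\hgt(a_sux)>y$ on a proportion $O(e^{-cy})$ of $u\in B$. The same holds on any ball in $U$ which contains $Bu_0$, provided only that $\hgt(u_0x)\le cs$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\se\in\mathfrak u$, the weights are nonnegative, and a vector of weight zero is killed by the triple and by $\mathfrak u$. The subalgebra they generate is generated by all nontrivial irreducible $\mathfrak{sl}_2$-submodules of $\g$. It is therefore an ideal. Since it contains $\se$, it is the Lie algebra of $G^{\rm nc}$. This proves the first part.

Let $0\ne v\in V'$. The span of $Bv$ equals the span of $Uv$, so it contains a nonzero $U$-fixed vector. Hence some $uv$ with $u\in B$ has a nonzero component of positive weight. By compactness, $\sup_{u\in B}|a_suv|\gg e^{s/2}|v|$.

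For the second part, we may assume that $\cX$ is not compact. Let $w=w^0+w'\in\bigwedge^j\Lambda_x$ represent a sublattice. Then $w^0$ is fixed by $G$ and lies in a lattice independent of $x$. So either $|w^0|\gg1$, or $|w'|=|w|\gg e^{-\ell cs}$. In both cases $\sup_B|a_suw|\gg1$ if $c$ is small, and Theorem \ref{thm:KM} applies.
\end{proof}

The following proposition is a uniform version of a result of \cite{SW}. We include the proof.

\begin{prop}\label{prop:equi}
Fix $R$. Let $\eta_i$ be ergodic $U$-invariant probability measures with $\eta_i(\cX_R)>0$, and let $s_i\to\infty$. Then $a_{s_i}\eta_i\to dx$.
\end{prop}
\begin{proof}
For $\eta_i$-almost every $x$, the orbit $Ux$ meets $\cX_R$. Average Lemma \ref{lemma:expand}(2) over growing balls in $U$. By Fatou's lemma, $a_{s_i}\eta_i(\cX\setminus\cX_y)\ll e^{-cy}$ for large $i$. We may thus assume that $a_{s_i}\eta_i$ converges to a probability measure. These measures are $U$-invariant and ergodic. Take $F$ and $g_i$ from Theorem \ref{thm:MS}.

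Let $v$ be a rational generator of $\bigwedge^{\dim F}\mathrm{Lie}\,F$. It is fixed by $F$, as $F$ is unimodular. Since $U\subset g_iFg_i^{-1}$, the vector $g_iv$ is fixed by $U$. Choose a bounded sequence $k_i\in G$ with $k_i\Gamma$ in the support of $\eta_i$, and $\gamma_i\in\Gamma$ with $a_{s_i}k_i\gamma_i\in g_iF$. Then
\[ k_i\gamma_iv=a_{-s_i}g_iv. \]
By Lemma \ref{lemma:expand}(1), this sequence is bounded and its $V'$-component tends to $0$. As $\Gamma v$ is discrete, $v\in V^0$. So the normalizer of $\mathrm{Lie}\,F$ is a $\Q$-subgroup containing $G^{\rm nc}$. The smallest such subgroup is normalized by $\mathbf G(\Q)$, hence equals $\mathbf G$. Thus $F$ is normal and nontrivial, and $F=G$.
\end{proof}

\section{Lattice points in the cusps}\label{sect:cusp}

In this section, we estimate $m$ over a bounded part of $\g$ by the geometry of numbers. We then propagate the upper bound to all scales.

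\subsection{Upper bounds}

\begin{lemma}\label{lemma:fiber}
Fix $\gamma\in\mathbf{G}(\Q)$ and $\emptyset\ne I\subset\Pi$. Let $H\in\fa^+$, $T\ge1$ and $\bar X\in\fm_I$, and write $\dim\cO_{\bar X}=2\bar n$. The number of $X\in\cO\cap\gamma\Lambda\cap(\bar X+\n_I)$ with $|e^{-H}X|\le T$ which are not induced by $\p_I$ is
\[ \ll T^{n-\bar n}\exp\Big(2\rho_I(H)-\min_{\alpha\in I}\alpha(H)\Big). \]
\end{lemma}
\begin{proof}
The points $X-\bar X$ lie in a fixed lattice of $\n_I$, and in a box whose side along $\g_\beta$ is $O(Te^{\beta(H)})$. By Lemma \ref{lemma:induction}, they lie on a variety of dimension $j\le\min(n-\bar n,\dim\n_I-1)$. Its degree is bounded, as there are finitely many such varieties up to the Levi subgroup.

A $j$-dimensional variety of bounded degree has, in a box with sides at least $1$, at most a constant times the product of the $j$ longest sides many lattice points. This follows by induction on $j$, slicing each component along a nonconstant coordinate. Here at least one side is omitted from the product.
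\end{proof}

For $H\in\fa^+$, let $H_{(1)}\ge H_{(2)}\ge\cdots$ be the values of the simple roots at $H$, followed by zeros.

\begin{lemma}\label{lemma:cell}
Let $E\subset\g$ be bounded. The product of $E$ with the cell $\mathcal{C}e^{-H}\gamma\Gamma$ has $m$-measure $O(e^{-H_{(b+1)}})$. Consequently, $m(E\times\cX_R)\ll(1+R)^b$.
\end{lemma}
\begin{proof}
We must count $X\in\cO\cap\gamma\Lambda$ with $|e^{-H}X|\ll1$. The trivial bound $O(e^{2\rho(H)})$ suffices if $H_{(b+1)}$ is bounded. Otherwise, let $I$ consist of $b+1$ simple roots with the largest values. Then all these $X$ lie in $\p_I$, and none of them is induced by $\p_I$, by the definition of $b$. There are $O(e^{2\rho(H)-2\rho_I(H)})$ choices of $\bar X$. Apply Lemma \ref{lemma:fiber} and multiply by the volume of the cell. The last claim follows by summing over $|H|\ll1+R$.
\end{proof}

\begin{prop}\label{prop:upper}
For $T\ge1$, $R\ge0$ and $H\in\fa^+$, we have
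\begin{align}
m(\{|X|\le T\}\times\cX_R)&\ll T^d(1+R+\log T)^b,\label{eq:upper}\\
\#\{X\in\cO\cap\Lambda\mid|e^{-H}X|\le T\}&\ll e^{2\rho(H)}T^d(1+|H|+\log T)^b.\label{eq:pointwise}
\end{align}
Moreover, any vague limit point of $e^{-dt}t^{-b}m_t$ as $t\to\infty$ is concentrated over the $2d$-dimensional orbits in $\AC(\cO)$.
\end{prop}
\begin{proof}
Call a point of $\g$ {\it tame} if it has a neighborhood $E$ such that $m_t(E\times\cX_R)\ll e^{dt}(1+R+t)^b$ for all $t,R\ge0$. By Lemma \ref{lemma:cell}, points outside $\AC(\cO)$ are tame. We show that $\se\in\AC(\cO)$ is tame by descending induction on $n_\se$. By the induction hypothesis, all points of $G(S\setminus\{\se\})$ are tame.

Let $S_0\subset S$ be a compact neighborhood of $\se$ which is stable under $\theta_t$ for $t\ge0$. Let $S_1$ be the closure of $S_0\setminus\theta_1S_0$. By (\ref{eq:slice}), for integers $0\le j\le t$,
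\[ \sigma_t(\theta_jS_1\times\cX_R)=\sigma_{t-j}(S_1\times a_{-j}\cX_R)\ll e^{(d-n_\se)(t-j)}(1+R+t)^b. \]
If $n_\se=d$, then $S_1$ misses $\AC(\cO)$, and the left side vanishes unless $t-j$ is bounded. Also $\sigma_t(\theta_{\lfloor t\rfloor}S_0\times\cX_R)\ll(1+R+t)^b$ by Lemma \ref{lemma:cell}. Summing, we get in all cases
\begin{equation}\label{eq:shell}
\sigma_t(\theta_jS_0\times\cX_R)\ll e^{(d-n_\se)(t-j)}(1+R+t)^b.
\end{equation}
Taking $j=0$ and using (\ref{eq:slice}), we see that $\se$ is tame. Now (\ref{eq:upper}) follows from the compactness of the unit ball. Restricting (\ref{eq:upper}) to $\mathcal{C}e^{-H}\Gamma$ gives (\ref{eq:pointwise}).

Let $m_\infty$ be a limit point. It is supported over $\AC(\cO)$. By (\ref{eq:shell}), $m_\infty|_S(\{\se\}\times\cX_R)\ll e^{-j(d-n_\se)}$ for all $j$. Hence $m_\infty(G\se\times\cX)=0$ if $n_\se<d$.
\end{proof}

\subsection{The main regions}
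Assume $b\ge1$. Let $\mathbf Q$ run over representatives of the finitely many $\Gamma$-conjugacy classes of rational parabolic subgroups of corank $b$. Choose a rational Levi decomposition $\mathfrak q=\fm\oplus\n$. Write $\mathbf Q(\R)=A_QM^1N$, where $A_Q=\exp\fa_Q$ is the connected split center of the Levi factor. Let $2\rho_Q$ be the trace of $\fa_Q$ on $\n$.

Fix a maximal compact subgroup $K$ of $G$. Let $\Omega_Q$ be a compact neighborhood of the base point in $M^1N/(\Gamma\cap\mathbf Q)$, stable under $N$ and $K\cap\mathbf Q(\R)$. For $0<\epsilon<1$, let $\fa_Q(\epsilon)$ be the set where all simple roots of $\fa_Q$ lie in $[\epsilon,1/\epsilon]$. Set
\[ \mathcal U(t)=\bigcup_{\mathbf Q}\{ke^{-tH}z\Gamma\mid k\in K,\ H\in\fa_Q(\epsilon),\ z\in\Omega_Q\}. \]
We represent $z$ by a bounded element $z_Mz_N\in M^1N$.

\begin{lemma}\label{lemma:region}
Let $0\le f\in C_c(\cO)$.
\begin{enumerate}
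\item Given $C_0,\delta>0$, one can choose $\epsilon$ and the sets $\Omega_Q$ such that $m(f\otimes1_{\cX_{C_0t}\setminus\mathcal U(t)})\le\delta t^b$ for large $t$.
\item There are constants $c_Q>0$ such that $t^{-b}m(f\otimes1_{\mathcal U(t)})$ converges to
\begin{equation}\label{eq:region}
\sum_{\mathbf Q}c_Q\int_{K\times\fa_Q(\epsilon)\times\Omega_Q}\sum_{\bar X}\int_\n f(kz_M(\bar X+Y))\,dY\,dk\,dH\,dz.
\end{equation}
Here $\bar X\in\fm$ runs over the images of the elements of $\cO\cap\Lambda$ induced by $\mathfrak q$, and $f$ is extended by zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the cells which meet $\cX_{C_0t}$. By Lemma \ref{lemma:cell}, those with $H_{(b+1)}>A$ or $H_{(b)}<2\epsilon t$ contribute $O((e^{-A/2}+\epsilon)t^b+t^{b-1})$. For the other cells, $H$ is at distance $O(A)$ from a face of $\fa^+$ of dimension $b$. By the Iwasawa decomposition, they lie in $\mathcal U(t)$ if $\epsilon$ is small and the $\Omega_Q$ are large in terms of $A$. This proves the first part.

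Let $g=ke^{-tH}z$, with $t$ large. The vectors of $g\Lambda$ of length at most $e^{-\epsilon t/2}$ span exactly $g\n$. Hence the pieces of $\mathcal U(t)$ are disjoint, and each of them is an injective image from $G/(\Gamma\cap\mathbf Q)$. On each piece, $dx$ is a constant multiple of $t^be^{-2t\rho_Q(H)}dk\,dH\,dz$.

If $X\in\Lambda$ and $f(gX)\ne0$, then $|e^{-tH}X|\ll1$. So $X\in\mathfrak q$, its image $\bar X$ lies in a finite set, and $X-\bar X$ lies in a box with sides $\asymp e^{t\beta(H)}$. This box has $O(e^{2t\rho_Q(H)})$ lattice points. The points which are not induced by $\mathfrak q$ lie on a proper subvariety, and they have density zero.

For the other values of $\bar X$, the function $Y\mapsto f(kz_M(\bar X+Y))$ is in $C_c(\n)$. We have $gX=kz_Me^{-tH}z_NX$. As $X$ runs over $\Lambda\cap(\bar X+\n)$, the points $e^{-tH}z_NX$ form an affine lattice in $\bar X+\n$. Its mesh tends to zero, and its covolume is a constant times $e^{-2t\rho_Q(H)}$. So we have a Riemann sum, and (\ref{eq:region}) follows by dominated convergence.
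\end{proof}

By the definition of $b$, some $\mathfrak q$ induces a point $X\in\cO\cap\Lambda$. If $f(X)>0$, then (\ref{eq:region}) is positive. For $\se\in\AC(\cO)$ we have $\cO\subset GS$, so $f\le\bar k$ for some $k$. By (\ref{eq:slice}),
\begin{equation}\label{eq:lower}
\sigma(S\times\cX_R)\gg R^b\quad\text{for large }R.
\end{equation}
This is also true when $b=0$, since $m\ne0$.

\section{The connection between induction and non-divergence}\label{sect:connection}

Let $\mathbf G$ and $\cO$ be as in Theorem \ref{mainthm}, and fix $\se\in\AC(\cO)$ with $n_\se=d$. Since $\cO\cap S$ is bounded, $\sigma_t$ is supported where $|Z-\se|\ll e^{-t}$. By (\ref{eq:slice}) and (\ref{eq:upper}),
\begin{equation}\label{eq:mass}
\sigma_t(S\times\cX_R)\ll(1+R+t)^b.
\end{equation}
This section is devoted to the following theorem.

\begin{theorem}\label{thm:slice}
\begin{enumerate}
\item There is $R$ such that $\sigma_t(S\times\cX_R)\gg t^b$ for large $t$.
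\item If $d=n$ or $b=0$, then $t^{-b}\sigma_t$ converges vaguely to $\kappa\,\delta_\se\otimes dx$ for some $\kappa>0$.
\end{enumerate}
\end{theorem}

The proof occupies Sections \ref{subsect:stable}--\ref{subsect:proof}. We first explain how it implies the main theorem.

\begin{proof}[Proof of Theorem \ref{mainthm}]
The upper bound is (\ref{eq:pointwise}) with $H=0$. By (\ref{eq:slice}) and Theorem \ref{thm:slice}(1), $m(\{|X|\le T\}\times\cX_R)\gg T^d(\log T)^b$ for some fixed $R$. The left side is at most $N_\cO(CT)$. This proves the first part.

For the second part, apply Theorem \ref{thm:slice}(2) to each $2d$-dimensional orbit in $\AC(\cO)$. By (\ref{eq:slice}) and the last claim of Proposition \ref{prop:upper}, $e^{-dt}t^{-b}m_t$ converges to $\mu\otimes dx$, with $\mu$ of the stated form. Test this against $f\otimes\phi$, where $\phi\ge0$ has integral $1$ and is supported near the base point. We have $f(gX)\to f(X)$ uniformly as $g\to1$. In view of the upper bound, letting the support of $\phi$ shrink gives the limit formula. This formula shows that $\mu$ is homogeneous of degree $d>0$. So spheres are $\mu$-null, and the formula for $N_\cO(T)$ follows.
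\end{proof}

\subsection{Stable sublattices}\label{subsect:stable}
Let $\Delta$ be a Euclidean lattice and $A$ an endomorphism of its span. A proper sublattice $W$ is {\it $r$-separated} if $\lambda_{\min}(\Delta/W)\ge e^r\lambda_{\max}(W)$. It is {\it stable} if $A$ preserves its span. We say that $(A,\Delta)$ is {\it $r$-adapted} if
\begin{itemize}
\item every $r$-separated sublattice is stable, and
\item some stable sublattice $W$ satisfies $\lambda_{\max}(W)\le e^r\lambda_{\min}(\Delta)$.
\end{itemize}
We call $(X,x)$ $r$-adapted if $(\ad X,\Lambda_x)$ is so. Moving $(X,x)$ by a bounded element of $G$ changes $r$ by $O(1)$.

The next lemma combines the use of exponential polynomials in \cite{EMS2} with a Harder--Narasimhan argument in the spirit of \cite{dS}.

\begin{lemma}\label{lemma:adapted}
The pairs $(X,x)$ with $|X|\le T$ and $\hgt x\le R$ which are not $r$-adapted have $m$-measure $O(e^{-cr}T^d(1+R+\log T)^b)$.
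\end{lemma}
\begin{proof}
Fix an integer $q\ge1$ with $q[\Lambda,\Lambda]\subset\Lambda$. Consider any pair $(A,\Delta)$ of rank at most $\ell$ such that $qA\Delta\subset\Delta$ and the eigenvalues of $A$ are among those of $\ad X$, $X\in\cO$. Write $W_s=e^{sA}W$. The Pl\"ucker coordinates of $W_s$ and the function $(\cov W_s)^2$ lie in a fixed finite-dimensional space of exponential polynomials. So they are uniformly good on $3^\ell\mathcal I$, for some fixed interval $\mathcal I$ centered at $0$.

We claim that $(A,\Delta_s)$ is $r$-adapted outside a proportion $O(e^{-cr})$ of $s\in\mathcal I$. Set
\[ \|W\|=\sup_{s\in\mathcal I}\cov W_s,\qquad L=\min_W\|W\|^{1/\rk W}. \]
By Theorem \ref{thm:KM}, $\lambda_{\min}(\Delta_s)\gg L$ on a set $\mathcal I'$ filling at least half of $\mathcal I$.

Suppose that $\|W\|\ll L^{\rk W}$, and let $w(s)$ be the Pl\"ucker vector of $W_s$. For $s\in\mathcal I'$, Minkowski's second theorem gives $|w(s)|\asymp L^{\rk W}$ and $\lambda_{\max}(W_s)\ll L$. As all norms on our space of functions are equivalent, $|w'(s)|\ll\|W\|\ll|w(s)|$. This means that the map induced by $A$ from the span of $W_s$ to the quotient by that span has bounded norm.

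Let $W^+$ be the primitive hull of $W+qAW$. It follows that $\cov W^+_s\ll L^{\rk W^+}$ on $\mathcal I'$. By goodness, $\|W^+\|\ll L^{\rk W^+}$. Start from a sublattice which realizes $L$, and repeat this at most $\ell$ times. We obtain a stable sublattice $W^1$ with $\|W^1\|\ll L^{\rk W^1}$.

Outside a proportion $O(\epsilon^\alpha)$ of $\mathcal I$, we have $\lambda_{\min}(\Delta_s)\ge\epsilon L$, and hence $\lambda_{\max}(W^1_s)\ll\epsilon^{-\ell}\lambda_{\min}(\Delta_s)$. For a suitable $\epsilon\asymp e^{-r/\ell}$, we get $\lambda_{\max}(W^1_s)<e^r\lambda_{\min}(\Delta_s)$. Then any $r$-separated sublattice of $\Delta_s$ contains $W^1_s$. Its image in $\Delta_s/W^1_s$ is zero or $r$-separated. The claim follows by induction on the rank.

By Lemma \ref{lemma:holonomy} for the zero triple, $m$ is invariant under $(X,x)\mapsto(X,\exp(sX)x)$. For $s\in\mathcal I$ and $|X|\le T$, this changes $\hgt x$ by $O(1+\log T)$, because the eigenvalues of $\ad X$ are fixed. Average over $s\in\mathcal I$, and use the claim together with (\ref{eq:upper}).
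\end{proof}

For an $x$-rational parabolic subalgebra $\p$ with nilradical $\n\neq 0$, define its {\it depth} by
\[ \dep(\p,x)=-\log\cov(\n\cap\Lambda_x). \]
Let $\mathcal P(X,x)$ be the set of maximal proper $x$-rational parabolic subalgebras which induce $X$. Let $D(X,x)$ be the maximum of their depths, or $-\infty$ if there are none. We always have $D(X,x)\le C(1+\hgt x)$. The following proposition gives a converse outside a small set.

\begin{prop}\label{prop:depth}
There are $c,C>0$ such that for all $T,r\ge1$,
\[ m\{|X|\le T,\ r\le\hgt x\le r+1,\ D(X,x)\le cr\}\ll T^n(r+\log T)^Ce^{-cr}. \]
\end{prop}
\begin{proof}
We may assume that $r$ is large. By Lemma \ref{lemma:adapted}, it is enough to consider $c'r$-adapted pairs, for a small fixed $c'$. There are $O(r^C)$ cells to consider. Let $x=ye^{-H}\gamma\Gamma$ with $y\in\mathcal C$, and choose $\alpha\in\Pi$ with $\alpha(H)=H_{(1)}\gg r$.

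There is an open interval $(r_1,r_2)\subset[0,\alpha(H)]$ of length at least $\alpha(H)/\ell$ which contains no value $\beta(H)$ of a root. Set $V=\bigoplus_{\beta(H)\ge r_2}\g_\beta$. The sublattice $yV\cap\Lambda_x$ is $(r_2-r_1-O(1))$-separated, so $y^{-1}X$ normalizes $V$. The normalizer of $V$ is a standard rational parabolic subalgebra. It does not contain $\g_{-\alpha}$, since $0\ne[\g_{-\alpha},\g_\alpha]\subset\g_0$. Therefore $X\in y\p_{\{\alpha\}}$.

The depth of $y\p_{\{\alpha\}}$ is $2\rho_{\{\alpha\}}(H)+O(1)$, which exceeds $cr$ if $c$ is small. So this subalgebra does not induce $X$.

We now count the points $X'=e^Hy^{-1}X\in\gamma\Lambda$. Their images in $\fm_{\{\alpha\}}$ lie in a fixed lattice and in finitely many orbits. Apply (\ref{eq:pointwise}) to the derived algebra of $\fm_{\{\alpha\}}$. An orbit of dimension $2\bar n$ contains
\[ \ll e^{2\rho(H)-2\rho_{\{\alpha\}}(H)}T^{\bar n}(r+\log T)^C \]
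of these images. By Lemma \ref{lemma:fiber}, the number of $X'$ is $O(e^{2\rho(H)-\alpha(H)}T^n(r+\log T)^C)$. Multiply by the volume of the cell.
\end{proof}

The factor $T^n$ in Proposition \ref{prop:depth} is the reason for the hypothesis $d=n$.

\subsection{The time of arrival}
In this subsection, assume $d=n$ and $b\ge1$. Then $\cO\cap S$ is finite and $G^{\rm nc}=G$.

Let $Z\in\cO\cap S$, and let $\p$ be a proper real parabolic subalgebra inducing $Z$. Let $v_\p$ span the top exterior power of its nilradical. Let $w(\p)=w(\p,Z)$ be the largest weight of $\sh/2$ occurring in $v_\p$. Then
\begin{equation}\label{eq:speed}
\dep(a_t\p,a_tx)=\dep(\p,x)-w(\p)t+O(1),\qquad t\ge0.
\end{equation}

We have $w(\p)>0$. Indeed, $a_t\p$ contains $a_t\g^Z=\g^{\theta_tZ}$, which tends to $\g^\se$ because the dimensions agree. So the parabolic subalgebra $\lim a_t\p$ contains $\mathfrak u$. Thus the top weight component of $v_\p$ is fixed by $U$. It is not fixed by $G$, and Lemma \ref{lemma:expand}(1) applies.

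Define
\[ \tau(Z,x)=\max\Big(0,\ \max_{\p\in\mathcal P(Z,x)}\frac{\dep(\p,x)}{w(\p)}\Big). \]

\begin{prop}\label{prop:arrival}
The limit $\kappa=\lim_{t\to\infty}t^{-b}\sigma\{\tau\le t\}$ exists, and $0<\kappa<\infty$.
\end{prop}
\begin{proof}
Since $\tau\ll1+\hgt x$, positivity follows from (\ref{eq:lower}). For the existence, we treat one point $Z\in\cO\cap S$ at a time.

For $g$ near $1$, set $w(g\p,gZ)=w(\p,Z)$. This is well defined, as the identity component of the stabilizer of $Z$ fixes each $\p$. It extends $\tau$ to a neighborhood of $Z$ in $\cO$, and $\tau(gZ,gx)=\tau(Z,x)+O(1)$. By (\ref{eq:slice}), it suffices to prove that $t^{-b}m(f1_{\tau\le t})$ converges for $0\le f\in C_c(\cO)$ supported in this neighborhood.

By Proposition \ref{prop:depth} with bounded $T$, the pairs with $\tau\le t$ and $\hgt x\ge C_0t$ contribute $o(1)$ if $C_0$ is large. By Lemma \ref{lemma:region}(1), it suffices to prove convergence after restricting to $x\in\mathcal U(t)$. We return to the proof of Lemma \ref{lemma:region}(2). Fix $\mathbf Q$, $\bar X$ and $(k,H,z)$, and put $g=ke^{-tH}z$. Recall that $X$ ranges over a box all of whose sides tend to infinity.

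Let $\mathcal V$ be the intersection of the affine space $\bar X+\n$ with the complex orbit containing $\cO$. It is a dense open $\Q$-subvariety. The inducing parabolic subalgebras conjugate to some $\p_{\{\alpha\}}$ form a finite \'etale cover of $\mathcal V$ over $\Q$. Let $\p_1,\dots,\p_j$ be its sections over $\Q$. The rational points of its other components have thin image in $\mathcal V$. A thin set has arbitrarily small density modulo suitable integers \cite[\S3.6]{Se}, so it has density zero in our boxes. Outside this set,
\[ \mathcal P(gX,g\Gamma)=\{g\p_1(X),\dots,g\p_j(X)\}. \]

Represent the nilradical of $\p_i(X)$ by a Pl\"ucker vector $v_i(X)$, whose coordinates are polynomials on $\bar X+\n$ with no common nonconstant factor. Then $v_i$ does not vanish on $\mathcal V$. We scale it so that it has integral coefficients, for a basis of $\Lambda$ and for integral coordinates on the boxes. Let $c_i(X)$ be the greatest common divisor of its coordinates.

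The upper density of $\{c_i>A\}$ tends to $0$ as $A\to\infty$. For large primes, this is the Ekedahl sieve in the form of \cite[Lemma 5.1]{Po}: the upper density of the points where two coprime polynomials have a common prime divisor $p\ge A$ tends to $0$, for boxes of arbitrary shape. For each of the remaining primes, a nonzero polynomial is rarely divisible by a high power of it.

The connected group $A_QN$ preserves $\mathcal V$, so each section $\p_i$ is equivariant under it. Since $v_i$ is unique up to a scalar, there is a linear form $\chi_i$ on $\fa_Q$ such that
\[ g\,v_i(X)=e^{-t\chi_i(H)}\,kz_M\,v_i(e^{-tH}z_NX). \]
If $f(gX)\neq0$, then $\bar X+Y:=e^{-tH}z_NX$ lies in a fixed compact subset of $\mathcal V(\R)$. Hence
\[ \dep(g\p_i(X),g\Gamma)=t\chi_i(H)+\log c_i(X)+O(1). \]
Moreover $g\p_i(X)=kz_M\p_i(\bar X+Y)$. So its weight $w_i$ is a locally constant function of $(k,z_M,Y)$ with finitely many positive values.

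For almost every $H$, no $\chi_i(H)$ equals one of these values. For such $H$, outside a set of $X$ of density zero, $\tau\le t$ is equivalent to
\[ \chi_i(H)\le w_i\quad\text{for all }i. \]
By dominated convergence, the limit exists. It is given by (\ref{eq:region}) with this condition inserted.
\end{proof}

\subsection{Proof of Theorem \ref{thm:slice}}\label{subsect:proof}
The measure $\sigma_t$ need not be $U$-invariant, but it is nearly so. The map $(Y,Z)\mapsto\exp(Y)Z$ from $[\mathsf f,\g]\times S$ to $\g$ is a local diffeomorphism at $(0,\se)$. So for $u\in B$ and $Z\in S$ near $\se$, we can write
\[ uZ=\exp(Y)\vartheta_u(Z),\qquad |Y|\ll|Z-\se|. \]
Put $h_u(Z)=\exp(-Y)u$. The derivative of $\vartheta_u$ at $\se$ is the action of $u$ on $\g/[\g,\se]$, so its Jacobian satisfies $J_u(\se)=1$. By Lemma \ref{lemma:holonomy}, for all large $t$ and all $u\in B$,
\begin{equation}\label{eq:almost}
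\int\phi(x)\,d\sigma_t=\int\phi(h_u(Z)x)J_u(Z)\,d\sigma_t.
\end{equation}

\begin{lemma}\label{lemma:tight}
There is $c>0$ such that, if $1/c\le s\le ct$ and $y\ge0$, then
\[ \sigma_t\{\hgt x\le cs,\ \hgt(a_sx)>y\}\ll e^{-cy}t^b. \]
\end{lemma}
\begin{proof}
On the support of $\sigma_t$ we have $|Y|\ll e^{-t}$, so $a_s\exp(Y)a_{-s}$ is bounded. By (\ref{eq:almost}), for each $u\in B$ the left side is
\[ \ll\sigma_t\{\hgt x\le cs+C,\ \hgt(a_sux)>y-C\}. \]
Average over $u\in B$, and use Lemma \ref{lemma:expand}(2) and (\ref{eq:mass}).
\end{proof}

{\it The general case.} Take $s=c_1t$ and $t'=t-s$, with $c_1$ so small that Lemma \ref{lemma:tight} applies at time $t'$.

Let $Z$ be in the closure of $\cO\cap S$, and let $w$ be the Pl\"ucker vector of a subspace stable under $\ad Z$. Then $w$ is an eigenvector of $Z$. Since $Z-\se$ has nonpositive weights, $\se$ kills the top weight component of $w$. So this weight is nonnegative. By compactness, $|a_{t'}w|\gg|w|$, uniformly in $Z$ and $w$.

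Now let $Z\in\cO\cap S$ and $\hgt x\le\delta t$. Then every sublattice of $a_{t'}\Lambda_x$ which is stable under $\ad(a_{t'}Z)$ has covolume $\gg e^{-\ell\delta t}$. Also $\hgt(a_{t'}x)\ll t$. By Lemma \ref{lemma:adapted} and (\ref{eq:slice}), the pair $(a_{t'}Z,a_{t'}x)$ is $\delta t$-adapted outside a set of $\sigma$-measure $o(1)$. For an adapted pair, we get
\[ \hgt(a_{t'}x)\le(\ell+1)\delta t+O(1). \]
Fix $\delta>0$ so small that this is at most $cs$. Lemma \ref{lemma:tight} gives
\begin{equation}\label{eq:general}
\sigma_t(S\times\cX_y)\ge\sigma(S\times\cX_{\delta t})-Ce^{-cy}t^b-o(1).
\end{equation}
Together with (\ref{eq:lower}), this proves the first part of the theorem.

For the second part, we claim that there is $\kappa>0$ such that for each fixed $y$,
\begin{equation}\label{eq:sandwich}
\kappa-Ce^{-cy}-o(1)\le t^{-b}\sigma_t(S\times\cX_y)\le\kappa+o(1).
\end{equation}

{\it Case $b=0$.} By (\ref{eq:mass}), $\sigma$ is finite. Let $\kappa$ be its total mass. Then (\ref{eq:sandwich}) follows from (\ref{eq:general}).

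{\it Case $d=n$ and $b\ge1$.} Take $\kappa$ from Proposition \ref{prop:arrival}. If $\hgt(a_tx)\le y$, then $\tau(Z,x)\le t+O(1+y)$ by (\ref{eq:speed}). This gives the upper bound.

For the lower bound, take $s=t^{2/3}$ and $t'=t-s$. The set $\{\tau\le t'\}$ has $\sigma$-measure $(\kappa+o(1))t^b$. On this set $D(a_{t'}Z,a_{t'}x)\le O(1)$, again by (\ref{eq:speed}). By Proposition \ref{prop:depth}, (\ref{eq:slice}) and the equality $d=n$, the part of it where $\hgt(a_{t'}x)\ge\sqrt t$ has measure
\[ \ll\sum_{r\ge\sqrt t-C}(r+t)^Ce^{-cr}=o(1). \]
Lemma \ref{lemma:tight} applies to the remaining part. This proves (\ref{eq:sandwich}).

Finally, let $\mathcal L$ be the set of measures $\nu$ on $\cX$ such that $\delta_\se\otimes\nu$ is a vague limit point of $t^{-b}\sigma_t$. By (\ref{eq:sandwich}), each $\nu\in\mathcal L$ has mass $\kappa$, and $\nu(\cX\setminus\cX_y)\le Ce^{-cy}$. By (\ref{eq:almost}), it is $U$-invariant. For any $s>0$, we have $\nu=a_s\nu_s$ for some $\nu_s\in\mathcal L$.

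Decompose $\nu_s$ into ergodic components. Those which give no mass to $\cX_y$ have total weight at most $Ce^{-cy}$. By Proposition \ref{prop:equi}, the translates by $a_s$ of the others tend uniformly to $dx$ as $s\to\infty$. Letting $y\to\infty$, we get $\nu=\kappa\,dx$. \qed

\section{Applications}\label{sect:applications}

In this section, we compute $d$ and $b$ in several situations. The three results below give the three parts of Theorem \ref{thm:application}.

\begin{prop}
We have $d=n$ if $G$ is a complex group, or if $\ad X$ has only real eigenvalues for $X\in\cO$.
\end{prop}
\begin{proof}
Suppose that $G$ is complex. By Borho--Kraft \cite{BK}, the closure of $\C^\times\cO$ contains a nilpotent orbit $G\se$ of the same dimension as $\cO$. So $S$ meets $z\cO$ for some $z\in\C^\times$. Applying $\theta_t$ with $t$ complex, we see that $S$ meets $\cO$.

In the second case, let $X=s+u$ be the Jordan decomposition. Let $\n$ be the sum of the positive eigenspaces of $\ad s$. Then $\cO\supset s+cu+\n$ for all $c>0$, so $\AC(\cO)\supset u+\n$. By Lemma \ref{lemma:induction}(1), the orbit of a generic element of $u+\n$ has dimension $2n$.
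\end{proof}

\begin{theorem}\label{thm:fiber}
Suppose that $X_0\in\Lambda$ and that $\AC(GX_0)$ contains a regular nilpotent element. Then the conclusion of Theorem \ref{thm:application}(2) holds for $X_0$.
\end{theorem}

A point of a Kostant slice satisfies this hypothesis, by Section \ref{subsect:slices}.

\begin{proof}
Set $n_0=(\dim\g-\rk\g_\C)/2$. The real points of the fiber of the adjoint quotient through $X_0$ form finitely many $G$-orbits. By Theorem \ref{mainthm}(1), those with $d<n_0$ are negligible. The others are regular and have $d=n=n_0$, and $GX_0$ is one of them. By Theorem \ref{mainthm}(2), it remains to compute $b$.

Let $X=s+u$ be a regular rational point of the fiber, and let $\mathbf L$ be the centralizer of $s$. By Lemma \ref{lemma:induction}(1), every parabolic subalgebra containing $X$ induces $X$. A rational one has a rational Levi factor containing $s$, whose split center lies in $\mathbf L$. So its corank is at most $\rk_\Q\mathbf L$.

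Conversely, $u$ is a regular nilpotent element of $\g^s$. It lies in a unique Borel subalgebra of $\g^s_\C$, which is therefore rational. Take a generic dominant cocharacter of a maximal split torus of this Borel subgroup. It defines a rational parabolic subalgebra of $\g$ which contains $X$ and has corank at least $\rk_\Q\mathbf L$.

The groups $\mathbf L$ attached to the regular rational points of the fiber are quasi-split inner forms of each other. Hence they have the same $\Q$-rank.
\end{proof}

\begin{theorem}
Theorem \ref{thm:application}(3) holds.
\end{theorem}
\begin{proof}
Let $J$ be the upper triangular nilpotent Jordan block of size $k$, and set
\[ X_0=\begin{pmatrix}J&E_{kk}\\ \mathrm{diag}(c_1,\dots,c_k)&-J^T\end{pmatrix}\in\mathfrak{sp}_{2k}(\Z). \]
Its characteristic polynomial is $z^{2k}+\sum_{i=1}^k(-1)^{k+i-1}c_iz^{2i-2}$. This equals $p$ for suitable integers $c_i$. Setting all $c_i=0$ gives a regular nilpotent element $\se$, and $X_0-\se$ has negative weights for the diagonal element $\sh$. So $\theta_tX_0\to\se$, and Theorem \ref{thm:fiber} applies with $n_0=k^2$.

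By its proof, $b$ is the largest length of a flag of nonzero rational isotropic subspaces stable under $X_0$. The matrix $X_0$ is cyclic, so its rational stable subspaces are the spaces $\ker q(X_0)$ with $q\mid p$. The orthogonal complement of $\ker q(X_0)$ is the image of $q(-X_0)$. Hence $\ker q(X_0)$ is isotropic if and only if $q(z)q(-z)$ divides $p(z)$.
\end{proof}

For example, take $p=z^4(z^2+1)^3(z^2-z-1)(z^2+z-1)$. Then $k=7$, and a maximal choice is $q=z^2(z^2+1)(z^2-z-1)$. So the count in $\mathfrak{sp}_{14}(\Z)$ is asymptotic to $c\,T^{49}(\log T)^4$.

\end{document}
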